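\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\OPT}{{\sf OPT}}
\newcommand{\Det}{{\sf Det}}
\newcommand{\Rand}{{\sf Rand}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\allowdisplaybreaks

\title{Sharp Competitive Ratios for Online Load Balancing\\ on Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How much is lost when jobs must be assigned to $m$ unrelated machines as soon as they arrive? For the makespan, the optimal competitive ratio has been known to be $\Theta(\log m)$ since the 1990s, but its leading constant has remained open. The lower bounds are about $\log_2 m$ for deterministic and $\ln m$ for randomized algorithms, against an upper bound of $e\log_2 m$. We determine both leading constants, and also the order of the next term: the optimal ratios are $\log_2 m+\Theta(\sqrt{\log m})$ and $\ln m+\Theta(\sqrt{\log m})$, respectively. In particular, unrelated machines are strictly harder than restricted assignment. For the $\ell_p$ norm of the loads, where the optimal deterministic ratio is about $p/\ln 2$, we prove that the optimal randomized ratio is $p+\Theta(1)$. Our algorithms are based on one-round walks for suitably designed cost functions, and our makespan bounds use a layered scaling resembling the one that Bil\`o and Vinci used for load balancing games.
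\end{abstract}

\section{Introduction}

In online load balancing, jobs arrive one at a time and each must be irrevocably assigned to one of $m$ machines. The machines are {\em unrelated} if the size of a job may depend arbitrarily on the machine. In the special case of {\em restricted assignment}, a job has a single size and a set of allowed machines. An assignment is evaluated by its maximum load (the {\em makespan}) or by the $\ell_p$ norm of its loads. The {\em competitive ratio} of an algorithm is the worst-case ratio between its expected cost and the offline optimum.

For restricted assignment, Azar, Naor and Rom \cite{ANR} determined the optimal ratio for the makespan up to an additive constant: it is $\log_2 m+O(1)$ for deterministic algorithms and $\ln m+O(1)$ for randomized ones. For unrelated machines, Aspnes et al.\ \cite{AAFPW} gave an $O(\log m)$-competitive algorithm. It needs an estimate of the optimum, and maintaining the estimate by doubling costs a factor of four. Caragiannis \cite{C08} obtained the ratio $e\log_2m$ by running the greedy algorithm for an $\ell_p$ norm with $p\approx\ln m$. To the best of our knowledge, no smaller leading constant was known, even with randomization, and no lower bound beyond those for restricted assignment was known.

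For the $\ell_p$ norm, the optimal deterministic ratio is $(2^{1/p}-1)^{-1}\approx p/\ln 2$ \cite{C08}. The same paper shows that randomization helps for $p=2,\ldots,137$. How much it can help has remained open, and recent progress concerns $p=2$ \cite{BK,HPYZ}.

\subsection{Our Contribution}

Let $\Det(m)$ and $\Rand(m)$ be the optimal deterministic and randomized ratios for the makespan on $m$ unrelated machines. We prove (Theorems \ref{thm:upper} and \ref{thm:lower}) that
\[
\Det(m)=\log_2m+\Theta(\sqrt{\log m}),\qquad \Rand(m)=\ln m+\Theta(\sqrt{\log m}).
\]
For the optimal randomized ratio $\Rand_p$ under the $\ell_p$ norm, with $p\ge2$, we prove (Theorems \ref{thm:pupper} and \ref{thm:plower}) that
\[
p+\frac1{50}\ \le\ \Rand_p\ \le\ p+2+16(40p^2)^{2/p}=p+O(1).
\]
Table \ref{tab} compares these results with the earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{||l||c|c||c||}
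\hline
& Known lower bound & Known upper bound & This work\\\hline\hline
$\Det(m)$ & $\log_2m$ \cite{ANR} & $e\log_2m$ \cite{C08} & $\log_2m+\Theta(\sqrt{\log m})$\\\hline
$\Rand(m)$ & $\ln m$ \cite{ANR} & $e\log_2m\approx3.92\ln m$ \cite{C08} & $\ln m+\Theta(\sqrt{\log m})$\\\hline
$\Rand_p$ & $\Omega(p)$ \cite{AAGKKV} & $p/\ln2\approx1.44\,p$ \cite{C08} & $p+\Theta(1)$\\\hline
\end{tabular}
\caption{Competitive ratios on unrelated machines, for large $m$ and large $p$.}\label{tab}
\end{table}

We use a greedy inequality that appears in the analysis of load balancing games by Bil\`o and Vinci \cite{BV}. They show that the performance of a {\em one-round walk}, in which arriving players act greedily, is governed by an inequality about a single resource, for general latency functions. They then make this inequality tight with layered instances. The latency at each level is a copy of the previous one, scaled along both axes, so that consecutive levels balance and only boundary terms are left over.

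A similar layering appears twice in our proofs. For the upper bound, we put all the levels inside one cost function, which is a sum of scaled copies of an exponential. Increasing the estimate of the optimum by a factor $1+1/K$ shifts each level onto the next, and this repays what the walk has lost since the previous increase. The walk therefore never restarts, and the constant factor due to doubling is replaced by an additive loss of $O(K+(\log m)/K)$. For the lower bound, we build an instance from $K$ geometrically scaled stages that forces every algorithm to suffer one of these two terms.

\subsection{Significance}

Our results show that unrelated machines have the same leading constants as restricted assignment, and that the two models nevertheless differ by an unbounded additive term. For deterministic algorithms, this term is the price of not knowing the optimal value (Remark \ref{rem:known}). The deterministic upper bound extends to online routing and vector scheduling (Corollary \ref{cor:routing}).

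For both objectives, randomization asymptotically improves the ratio by a factor of exactly $\ln2$. Together with \cite{C08}, our bounds imply that it helps for every integer $p\geq2$. For the sum of squared loads, we raise the randomized lower bound from $4$, which is the optimal fractional ratio \cite{BK}, to $\coth(1/4)>4.082$. Our upper bounds are designed for large $m$ and $p$, and they do not improve the known upper bound for $p=2$.

\subsection{Related Work}

Greedy load balancing under $\ell_p$ norms was first analysed in \cite{AAGKKV}, and its exact ratio was found in \cite{C08}. In \cite{BV}, tight bounds are given for one-round walks under general latency functions. That work evaluates the walk on the cost function that drives it, and does not consider the makespan, unrelated machines or randomization. Power functions with different exponents are treated in \cite{LLN}. Logarithmic ratios are obtained for vector scheduling in \cite{IKKP}, and through a minimax argument in \cite{KMPS}.

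For the sum of squared loads, the randomized ratio $5$ of \cite{C08} was lowered to $4.9843$ in \cite{BK} and to $4.69$ in \cite{HPYZ}, in both cases by negatively correlated rounding. Online rounding for the makespan is studied in \cite{LX}, with multiplicative guarantees. We need an additive guarantee, which we derive from online vector balancing \cite{ALS,KRR,AA} through the bit-by-bit rounding of \cite{LSV}. The balancing theorem of Aden-Ali \cite{AA} is the only non-standard result on which our four theorems rely.

\section{Definitions and Notation}

\paragraph{Instances.} The set of machines is $[m]:=\{1,\ldots,m\}$, with $m\ge 2$. On arrival, job $j$ reveals sizes $w_{ij}\in(0,\infty]$ for $i\in[m]$, at least one of which is finite. It must be assigned to a machine on which its size is finite. In our constructions, all sizes that are not specified are infinite. The {\em load} $L_i$ is the total size of the jobs on machine $i$.

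\paragraph{Quality Metrics.} The cost of an assignment is $\|L\|_\infty$ or $\|L\|_p$. We fix an optimal assignment, and write $\sigma^*_j$ for the machine it gives to job $j$, $O_i$ for its loads and $\OPT$ for its cost. An algorithm is {\em $R$-competitive} if its expected cost is at most $R\cdot\OPT$ on every fixed job sequence. The quantities $\Det(m)$, $\Rand(m)$ and $\Rand_p$ are the infima of the achievable values of $R$. For $\Rand_p$, the guarantee must hold for all $m$.

\paragraph{One-Round Walks.} Given an integer $n\ge1$, we split job $j$ into $n$ {\em pieces}, each of size $w_{ij}/n$ on machine $i$. Let $F:\R_{\ge0}\to\R$ be convex and non-decreasing, and let $t_{ij}\ge0$ be {\em tolls}. A {\em one-round walk} for $F$ processes the pieces in order. It puts a piece of job $j$ on a machine $i$ that minimizes
\[
F(L_i+w_{ij}/n)-F(L_i)+t_{ij}/n
\]
within a set of {\em admissible} machines, and it pays the toll $t_{ij}/n$. Unless stated otherwise, tolls are zero and every machine with $w_{ij}<\infty$ is admissible. With $n=1$ and $F(x)=xf(x)$, this is the walk of cooperative players with latency $f$ studied in \cite{BV}.

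\section{The Makespan}\label{sec:makespan}

In this section, we determine $\Det(m)$ and $\Rand(m)$ up to the constant in the second-order term.

\subsection{Preliminary Definitions and Technical Lemmas}

The first lemma is the greedy inequality of \cite{AAGKKV,C08} and \cite[Lemma 1]{BV}, extended to allow initial loads, pieces and tolls. Its proof is in the appendix.

\begin{lemma}\label{lem:walk}
Consider consecutive steps of a one-round walk for $F$ that take the loads from $L$ to $L'$ and pay a total toll $\Pi$. Assume that $\sigma_j^*$ is admissible whenever a piece of job $j$ is placed. Then
\[
\sum_i\big(F(L_i')-F(L_i)\big)+\Pi\ \le\ n\sum_i\big(F(L'_i+O_i/n)-F(L'_i)\big)+\sum_jt_{\sigma_j^*j}.
\]
\end{lemma}

We now define the layered cost function. Given integers $K,n\ge1$, let
\[
r:=\frac K{K+1},\qquad b:=\Big(1+\frac1n\Big)^n,\qquad u_h(x):=b^{\,r^hx},\qquad c_h:=r^{-h}\binom{K+h}h,
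\]
\[
\varphi(x):=\sum_{h=1}^Kc_hu_h(x),\qquad \psi(x):=\frac1r\sum_{h=1}^Kc_{h-1}u_h(x),\qquad B:=\frac{(K+1)c_K^2}4.
\]
Part (i) below turns a bound on $\varphi$ before a walk into a bound on $\psi$ after it. Part (ii) turns the bound on $\psi$ back into a bound on $\varphi$ once the loads are rescaled.

\begin{lemma}\label{lem:layer}
For every $x\ge0$:
\begin{itemize}
\item[(i)] $\psi(x)\le\varphi(x)-n\big(\varphi(x+1/n)-\varphi(x)\big)\le\varphi(x)$;
\item[(ii)] $\varphi(rx)\le r\psi(x)+(1-r)B$;
\item[(iii)] if $\psi(x)\le mB$, then $x\le r^{-1}\log_b(16^Km)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By Bernoulli's inequality,
\begin{equation}\label{eq:step}
u_h(x+1/n)=(1+1/n)^{r^h}u_h(x)\le(1+r^h/n)\,u_h(x).
\end{equation}
So the middle expression in (i) is at least $\sum_{h=1}^Kc_h(1-r^h)u_h(x)$. From $r^{-h}\ge1+h/K$ we get $1-r^h\ge h/(K+h)$, and hence $c_h(1-r^h)\ge c_{h-1}/r$. This proves the first inequality. The second holds because $\varphi$ is increasing.

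(ii) Since $u_h(rx)=u_{h+1}(x)$ and $c_0=1$, we have
\[
\varphi(rx)=r\psi(x)-u_1(x)+c_Ku_{K+1}(x).
\]
As $u_1\ge1$ and $r^K\le1/2$, we have $u_{K+1}=u_1^{r^K}\le\sqrt{u_1}$. The two boundary terms thus sum to at most $c_K\sqrt{u_1}-u_1\le c_K^2/4=(1-r)B$.

(iii) The bounds $r^{-K}\le e$ and $\binom{2K}K\le4^K/\sqrt{2K}$ give
\[
b^{rx}=u_1(x)\le r\psi(x)\le\frac{mKc_K^2}4\le\frac{e^2}8\,16^Km\le16^Km.\qedhere
\]
\end{proof}

The next lemma, also proved in the appendix, reassembles the pieces into whole jobs. The error on a machine depends only on the largest job involved there, and not on the number of jobs.

\begin{lemma}\label{lem:round}
Let $n$ be a power of two, and suppose that a deterministic online algorithm places the pieces, with final loads $L$. Let $s_i$ be the largest $w_{ij}$ among the jobs with a piece on $i$, or $0$ if there are none. There is a randomized online assignment of the whole jobs whose loads $Y$ satisfy
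\[
\E\exp\big(\lambda(Y_i-L_i)\big)\le\exp(16\lambda^2s_i^2)\qquad\text{for all }i\in[m],\ \lambda\in\R.
\]
\end{lemma}

For the lower bound we fix an online algorithm, and set $\kappa:=1$ if it is deterministic and $\kappa:=\ln2$ if it is randomized. In Lemma \ref{lem:halve} and in the proof of Theorem \ref{thm:lower}, {\em load means expected load}. A sequence built by inspecting expected loads does not depend on the random choices of the algorithm, so it is a legitimate fixed input. The following step is a version of the adversaries of \cite{ANR} that tolerates unequal initial loads.

\begin{lemma}[Halving]\label{lem:halve}
Let $\Lambda>0$ and $R\ge1$. Let $A$ be a set of $N$ machines, with $N$ even, whose loads are at most $R\Lambda$ and have average $\mu$. One can release $N/2$ jobs, each of size $\Lambda$ on a subset of $A$, and select $A'\subset A$ with $|A'|=N/2$, so that:
\begin{itemize}
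\item[(i)] the new jobs can be assigned to distinct machines of $A\setminus A'$;
\item[(ii)] the average load of the algorithm on $A'$ becomes at least $\mu+(\kappa-R/N)\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that the algorithm is deterministic. Number the machines of $A$ so that $L_1\ge\dots\ge L_N$, and release one job for each pair $\{2i-1,2i\}$. Let $A'$ consist of the machines that the algorithm chooses. Then (i) is clear. Before the release, $\sum_i(L_{2i-1}-L_{2i})\le L_1\le R\Lambda$, so $\frac2N\sum_iL_{2i}\ge\mu-R\Lambda/N$. The machine chosen in the $i$-th pair reaches a load of at least $L_{2i}+\Lambda$, which gives (ii).

Suppose that the algorithm is randomized. Starting from $A$, repeat the following $N/2$ times: release a job allowed on the current set, and then discard a least loaded machine of that set. Assigning each job to the machine discarded after it gives (i). Discarding never decreases the average, which therefore grows by at least
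\[
\Lambda\sum_{k=N/2+1}^N\frac1k\ \ge\ \Lambda\ln\frac{N+1}{N/2+1}\ \ge\ \Lambda\Big(\ln2-\frac1N\Big).\qedhere
\]
\end{proof}

\subsection{Main Theorems}

\begin{theorem}[Upper Bound]\label{thm:upper}
We have
\[
\Det(m)\le\log_2m+6\sqrt{\log_2m}+17,\qquad\Rand(m)\le\ln m+O(\sqrt{\log m}).
\]
\end{theorem}
\begin{proof}
Fix $K,n\geq1$. The algorithm keeps an estimate $\Lambda$, initially equal to $\min_iw_{i1}\le\OPT$. A {\em phase} is a period during which $\Lambda$ does not change. Define
\[
\Phi:=\sum_i\varphi(L_i/\Lambda),\qquad\Psi:=\sum_i\psi(L_i/\Lambda),
\]
where $L$ includes the pieces of all phases. A piece of job $j$ is handled as follows.
\begin{enumerate}
\item Declare machine $i$ admissible if $w_{ij}\le\Lambda$. If there is an admissible machine, tentatively make one step of the one-round walk for $F(x)=\varphi(x/\Lambda)$.
\item If a step was made and it results in $\Psi\le mB$, confirm it. Otherwise, discard the step, replace $\Lambda$ by $\Lambda/r$, and try the same piece again.
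\end{enumerate}

We claim that $\Phi\le mB$ at the start of each phase, and that the confirmed loads always satisfy $\Psi\le mB$. Parts (i) and (ii) of Lemma \ref{lem:layer} give $\varphi(0)\le r\varphi(0)+(1-r)B$, so $\Psi\le\Phi\le mB$ initially. Confirmed steps preserve $\Psi\le mB$ by definition. When $\Lambda$ is replaced by $\Lambda/r$, part (ii) shows that the new value of $\Phi$ is
\[
\sum_i\varphi(rL_i/\Lambda)\le r\sum_i\psi(L_i/\Lambda)+(1-r)mB\le mB.
\]
The new value of $\Psi$ is no larger, and the claim follows.

Next, we show that no attempt fails in a phase with $\Lambda\ge\OPT$. In such a phase, $\sigma_j^*$ is always admissible. Apply Lemma \ref{lem:walk} to the steps of the phase up to and including a tentative one, and let $x_i:=L_i'/\Lambda$. As $O_i\le\Lambda$, we get
\[
\sum_i\varphi(x_i)-mB\le n\sum_i\big(\varphi(x_i+1/n)-\varphi(x_i)\big).
\]
By Lemma \ref{lem:layer}(i), this implies $\sum_i\psi(x_i)\le mB$, so the step is confirmed.

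Thus $\Lambda$ increases only while $\Lambda<\OPT$. Every piece is eventually placed, and $\Lambda\le\OPT/r$ at all times. Since $\psi>0$, each term of $\Psi$ is at most $mB$. By Lemma \ref{lem:layer}(iii) and the admissibility rule,
\begin{equation}\label{eq:final}
\|L\|_\infty\le r^{-2}\log_b(16^Km)\cdot\OPT,\qquad \max_is_i\le\OPT/r\le2\,\OPT.
\end{equation}

For the deterministic bound, let $H:=\log_2m$, $K:=\lceil\sqrt H\rceil$ and $n:=1$. Jobs are not split and $b=2$, so the ratio is at most
\[
\Big(1+\frac1K\Big)^2(H+4K)=H+\frac{2H}K+4K+\frac H{K^2}+8+\frac4K\le H+6\sqrt H+17.
\]

For the randomized bound, let $K:=\lceil\sqrt{\ln m}\rceil$, and let $n$ be the least power of two with $n\geq K$. Then $\ln b\ge n/(n+1)\ge r$, and \eqref{eq:final} gives
\[
\|L\|_\infty\le r^{-3}(\ln m+K\ln16)\,\OPT=\big(\ln m+O(\sqrt{\log m})\big)\OPT.
\]
We assign the jobs by Lemma \ref{lem:round}. For $\lambda>0$, Jensen's inequality yields
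\[
\E\max_i(Y_i-L_i)\le\frac1\lambda\ln\sum_i\E e^{\lambda(Y_i-L_i)}\le\frac{\ln m}\lambda+64\lambda\,\OPT^2.
\]
The best choice of $\lambda$ gives $\E\|Y\|_\infty\le\|L\|_\infty+16\sqrt{\ln m}\cdot\OPT$, as required.
\end{proof}

The analysis has two main losses. The estimate may exceed the optimum by a factor $1+1/K$, which costs about $(\log m)/K$. Also, Lemma \ref{lem:walk} lets the optimum use every machine afresh in each phase, which costs about $K$. The following instance offers any algorithm a choice between these two losses.

\begin{theorem}[Lower Bound]\label{thm:lower}
We have
\begin{align*}
\Det(m)&\ge\log_2m+\tfrac14\sqrt{\log_2m}-O(\log\log m),\\
\Rand(m)&\ge\ln m+\tfrac14\sqrt{\log_2m}-O(\log\log m).
\end{align*}
\end{theorem}
\begin{proof}
Let $m$ be large and $H:=\log_2m$, and fix an $R$-competitive algorithm. We may assume that $R\le2H$. Let $q$ be the largest power of two not exceeding $m/H$, and define
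\[
T:=\log_2q-\lceil\log_2(2H)\rceil,\qquad K:=\lfloor\sqrt T\rfloor,\qquad\Lambda_h:=(1+1/K)^h.
\]
Since $T=H-O(\log H)$, it is enough to derive a contradiction from
\begin{equation}\label{eq:contra}
R<\kappa T-1+K/4.
\end{equation}
For $t\in[T]$, let $N_t:=q/2^{t-1}$. The choice of $T$ ensures that
\begin{equation}\label{eq:err}
\sum_{t=1}^T\frac R{N_t}\le\frac{R\,2^T}q\le1.
\end{equation}

\paragraph{The instance.} As $K+1\le H$, we can take disjoint sets $P_0,\ldots,P_{K-1},Q$ of $q$ machines each. We call $Q$ the {\em reservoir}. The input has stages $h=0,\ldots,K$, each made of $T$ rounds. Round $t$ works on an {\em active set} $A_t$ of $N_t$ machines. In a stage $h<K$ we start from $A_1:=P_h$, and round $t$ is as follows.
\begin{enumerate}
\item For each machine $i\in Q$, release a {\em filler} job. It has size $\Lambda_h/T$ on $i$, and size $\Lambda_hN_t/(2qK)$ on every machine of $A_t$.
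\item Apply Lemma \ref{lem:halve} to $A_t$ with $\Lambda=\Lambda_h$, and let $A_{t+1}$ be the selected half.
\end{enumerate}
In stage $K$ we start from $A_1:=Q$ and perform step 2 only, with $\Lambda=\Lambda_K$.

\paragraph{The optimum.} A completed stage $h<K$ can be scheduled entirely inside $P_h$ with makespan $\Lambda_{h+1}$. To do so, give each of the $N_t/2$ machines of $A_t\setminus A_{t+1}$ one halving job and $2q/N_t=2^t$ fillers of round $t$. Its load is then $\Lambda_h+\Lambda_h/K$.

During stage $h$, schedule all earlier stages in this way, which leaves the reservoir empty. Put the halving jobs of the current stage on distinct discarded machines. If $h<K$, put the fillers of the current stage on their reservoir machines, each of which receives at most $T$ jobs of size $\Lambda_h/T$. This shows that $\OPT\le\Lambda_h$ throughout stage $h$. Hence all loads of the algorithm are at most $R\Lambda_h$ during that stage, as Lemma \ref{lem:halve} requires.

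\paragraph{The algorithm.} Fix a stage $h<K$, and let $a_t$ be the expected fraction of the fillers of round $t$ that the algorithm puts on $A_t$. These fillers raise the average load of $A_t$ by $a_t\Lambda_h/(2K)$. The other fillers raise the average load of $Q$ by $(1-a_t)\Lambda_h/T$. At the end of the stage, the average load of $A_{T+1}$ is at most $R\Lambda_h$. By Lemma \ref{lem:halve} and \eqref{eq:err}, we get
\[
R\ \ge\ \kappa T-1+\frac1{2K}\sum_{t=1}^Ta_t.
\]
Together with \eqref{eq:contra}, this gives $\sum_ta_t<K^2/2\le T/2$. So the stage raises the average load of $Q$ by at least $\Lambda_h/2$. When stage $K$ begins, this average is at least
\[
\frac12\sum_{h=0}^{K-1}\Lambda_h=\frac K2(\Lambda_K-1)\ge\frac K4\Lambda_K,
\]
because $\Lambda_K\ge2$. By Lemma \ref{lem:halve} and \eqref{eq:err}, the last active set of stage $K$ has average load at least $(K/4+\kappa T-1)\Lambda_K$. Since all loads are at most $R\Lambda_K$, this contradicts \eqref{eq:contra}.
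\end{proof}

\begin{remark}\label{rem:known}
If $\OPT$ is given in advance, one can run the walk with $n=1$ and $F(x)=2^{rx/\OPT}$. This is the algorithm of \cite{AAFPW} with a tuned base. Lemma \ref{lem:walk} and \eqref{eq:step} give $(1-r)\sum_iF(L_i)\le m$. For $K=\lceil\log_2m\rceil$, the ratio is therefore $\log_2m+O(\log\log m)$. So, for deterministic algorithms, not knowing $\OPT$ costs an additive $\Theta(\sqrt{\log m})$.
\end{remark}

\subsection{Application to Routing and Vector Scheduling}

Suppose that each job reveals a finite set of non-zero vectors in $\R_{\ge0}^m$, one of which must be added to the load vector. This model includes virtual circuit routing in a network with $m$ edges \cite{AAFPW}. It also includes vector scheduling on unrelated machines \cite{IKKP}, where $m$ is the number of machines times the dimension.

\begin{corollary}\label{cor:routing}
In this model, the optimal deterministic ratio for the maximum load is $\log_2m+\Theta(\sqrt{\log m})$.
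\end{corollary}
\begin{proof}
The lower bound follows from Theorem \ref{thm:lower}. For the upper bound, take $n=1$ and start with $\Lambda$ equal to the optimum of the first job. Call a vector admissible if all its entries are at most $\Lambda$, and choose an admissible vector that minimizes the increase of $\Phi$. The proof of Lemma \ref{lem:walk} treats each resource separately and applies to vectors. The rest of the proof of Theorem \ref{thm:upper} is unchanged.
\end{proof}

For routing, each step of this algorithm is a shortest path computation.

\section{The Case of $\ell_p$ Norms}

In this section, we show that $\Rand_p=p+\Theta(1)$. The objective is homogeneous, so no estimate of the optimum is needed. We control the rounding error with tolls proportional to $w_{ij}^p$, a term familiar from the convex relaxations of \cite{AE,GKP}.

\begin{theorem}[Upper Bound]\label{thm:pupper}
For every real $p\ge2$, there is a randomized online algorithm whose loads $Y$ satisfy
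\[
\E\|Y\|_p\le\big(\E\|Y\|_p^p\big)^{1/p}\le\big(p+2+16(40p^2)^{2/p}\big)\OPT.
\]
\end{theorem}
\begin{proof}
Let $n$ be the power of two with $2p\le n<4p$. Run the one-round walk for $F(x)=x^p$ with tolls $t_{ij}=p^{p-1}w_{ij}^p$, and assign the jobs by Lemma \ref{lem:round}. All inequalities below are homogeneous, so we assume that $\OPT=1$.

Let $a:=\|L\|_p$, and write the total toll paid as $p^{p-1}S$. We have $\sum_jw_{\sigma^*_jj}^p\le\sum_iO_i^p=1$. Lemma \ref{lem:walk} and Minkowski's inequality give
\begin{equation}\label{eq:lp}
a^p+p^{p-1}S\le n\big((a+1/n)^p-a^p\big)+p^{p-1}\le p(a+1/n)^{p-1}+p^{p-1}.
\end{equation}
If $a\ge p$, dividing by $a^{p-1}$ yields $a\le pe^{1/n}+1\le p(1+2/n)+1\le p+2$. So $a\le p+2$ in every case. Dividing \eqref{eq:lp} by $p^{p-1}$ and using $1/n\le1/4$, we then get $S\le e^{9/4}p+1\le10p$. A piece of job $j$ on machine $i$ contributes $w_{ij}^p/n$ to $S$, and therefore
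\[
\sum_is_i^p\le nS\le40p^2.
\]

Fix a machine $i$ that holds some piece (otherwise $Y_i=0$), and let $M:=(L_i^2+32ps_i^2)^{1/2}$. Then $L_i/M\le1-16ps_i^2/M^2$. For $y\ge0$ we have $y^p\le M^pe^{p(y/M-1)}$. Lemma \ref{lem:round} with $\lambda=p/M$ thus gives
\[
\E Y_i^p\le M^p\exp\Big(p\Big(\frac{L_i}M-1\Big)+\frac{16p^2s_i^2}{M^2}\Big)\le M^p.
\]
Summing over $i$ and using the triangle inequality in $\ell_{p/2}$, we obtain
\[
\big(\E\|Y\|_p^p\big)^{2/p}\le\|L\|_p^2+32p\|s\|_p^2\le(p+2)^2+32p(40p^2)^{2/p}.
\]
The right-hand side is at most $\big(p+2+16(40p^2)^{2/p}\big)^2$.
\end{proof}

\begin{corollary}
For every integer $p\ge2$, the ratio $\Rand_p$ is strictly smaller than the optimal deterministic ratio $(2^{1/p}-1)^{-1}$.
\end{corollary}
\begin{proof}
For $p\le137$, this is proved in \cite{C08}. For $p\ge100$, we have $(40p^2)^{2/p}<1.3$, and so $\Rand_p\le p+23<p/\ln2-1/2\le(2^{1/p}-1)^{-1}$.
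\end{proof}

The lower bound uses nested sets of machines and growing job sizes, as do the constructions in \cite{AAGKKV,BK}. Our analysis also charges the algorithm for the fact that jobs are indivisible.

\begin{theorem}[Lower Bound]\label{thm:plower}
For every real $p\ge2$,
\[
\Rand_p\ \ge\ \rho_p:=\frac{(1-e^{-1})^{1/p}}{1-e^{-1/p}}\ \ge\ p+\frac1{50}.
\]
In particular, no randomized algorithm for the sum of squared loads has a ratio below $\rho_2^2=\coth(1/4)>4.082$.
\end{theorem}
\begin{proof}
For $\tau>0$, let $g(\tau):=(1-e^{-\tau})/(1-e^{-\tau/p})^p$, so that $g(1)=\rho_p^p$. Substituting $\tau=p\ln(1+1/x)$ with $x>0$, we find
\[
g(\tau)=(x+1)^p-x^p,\qquad g'(\tau)=-x(x+1)\big((x+1)^{p-1}-x^{p-1}\big).
\]
As $x$ decreases with $\tau$, the derivative is negative and increasing in $\tau$. Thus $g$ is convex and, with $\gamma:=-g'(1)>0$,
\begin{equation}\label{eq:tangent}
g(\tau)\ge g(1)+\gamma-\gamma\tau.
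\end{equation}

A {\em block} is the following random input on $q$ machines, all initially active. For $N=q,q-1,\ldots,1$, release a job of size $w_N:=N^{-1/p}$ on the $N$ active machines, and then discard one of them uniformly at random. Assigning each job to the machine discarded after it gives $\OPT^p\le H_q:=\sum_{N=1}^q1/N$.

Fix a deterministic algorithm, and let $C$ be its final value of $\sum_iL_i^p$ on a block. Define $U(y):=p\ln y$ for $y>0$, and $U(0):=-\ln q-1-g(1)/\gamma$. If the job of size $w_N$ is put on a machine of load $y$, let $\tau_N:=U(y+w_N)-U(y)$. If $y>0$, the job increases the cost by $g(\tau_N)/N$, and \eqref{eq:tangent} applies. If $y=0$, then $\tau_N\ge1+g(1)/\gamma$, so $g(1)+\gamma-\gamma\tau_N\le0$. Summing over the jobs gives
\begin{equation}\label{eq:C}
C\ge(g(1)+\gamma)H_q-\gamma\sum_{N=1}^q\frac{\tau_N}N.
\end{equation}
Now consider the average of $U(L_i)$ over the active machines. It starts at $U(0)$, and the job of size $w_N$ raises it by $\tau_N/N$. For $N\ge2$, the random discard preserves its conditional expectation. Just after the last job is placed, it is at most $\ln C$. Hence
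\[
\E\sum_{N=1}^q\frac{\tau_N}N\le\E\ln C-U(0)\le\ln\E C+H_q+1+\frac{g(1)}\gamma.
\]
With \eqref{eq:C}, this gives $\E C+\gamma\ln\E C\ge g(1)H_q-\gamma-g(1)$. So, for every $\delta\in(0,1)$, there is a $q$ such that $\E C\ge(g(1)-\delta)H_q$ for all deterministic algorithms.

To pass from the $p$-th power to the norm, release $D$ independent blocks on disjoint sets of machines, one after another. Given the earlier blocks, each block has expected cost at least $(g(1)-\delta)H_q$, and its cost is bounded by a function of $p$ and $q$. Apply Chebyshev's inequality to the sum of the martingale differences. As $D\to\infty$, the total cost is at least $(g(1)-2\delta)DH_q$ with probability tending to $1$, whereas $\OPT^p\le DH_q$ always. By Yao's principle, $\Rand_p\ge(g(1)-2\delta)^{1/p}$. Letting $\delta\to0$ gives $\Rand_p\geq\rho_p$. The claim on squared loads follows from $\E\|L\|_2^2\ge(\E\|L\|_2)^2$.

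Finally, let $\zeta(z):=\ln\frac{\sinh(z/2)}{z/2}$, so that $1-e^{-z}=ze^{-z/2+\zeta(z)}$. We have $\zeta(z)\le z^2/24$ and $\zeta(1)>0.0413$. Therefore
\[
\rho_p=p\exp\Big(\frac{\zeta(1)}p-\zeta\Big(\frac1p\Big)\Big)\ge p+\zeta(1)-\frac1{24p}\ge p+\frac1{50}.\qedhere
\]
\end{proof}

\section{Open Problems and Research Directions}

We have found the leading constants and the orders of the second terms, but not the constants in those terms. For deterministic makespan minimization, our proofs place the coefficient of $\sqrt{\log_2m}$ between $1/4$ and $6$. For $\ell_p$ norms, we do not know whether $\Rand_p-p$ converges. For squared loads, a gap remains between $4.082$ and the upper bound $4.69$ of \cite{HPYZ}.

Our rounding relies on each job loading a single machine. It is open whether randomization can improve the leading constant in the vector model of Corollary \ref{cor:routing}.

\begin{thebibliography}{99}
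\bibitem{AA} I. Aden-Ali. Optimal online discrepancy minimization in linear time. arXiv:2607.04388, 2026.
\bibitem{ALS} R. Alweiss, Y. P. Liu, M. Sawhney. Discrepancy minimization via a self-balancing walk. In {\em STOC}, 2021.
\bibitem{AAFPW} J. Aspnes, Y. Azar, A. Fiat, S. Plotkin, O. Waarts. On-line routing of virtual circuits with applications to load balancing and machine scheduling. {\em J. ACM} 44(3), 1997.
\bibitem{AAGKKV} B. Awerbuch, Y. Azar, E. F. Grove, M.-Y. Kao, P. Krishnan, J. S. Vitter. Load balancing in the $L_p$ norm. In {\em FOCS}, 1995.
\bibitem{AE} Y. Azar, A. Epstein. Convex programming for scheduling unrelated parallel machines. In {\em STOC}, 2005.
\bibitem{ANR} Y. Azar, J. Naor, R. Rom. The competitiveness of on-line assignments. {\em J. Algorithms} 18(2), 1995.
\bibitem{BV} V. Bil\`o, C. Vinci. The impact of selfish behavior in load balancing games. arXiv:2202.12173, 2022. Preliminary version in {\em ESA}, 2017.
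\bibitem{BK} S. Borst, D. Kashaev. Improved online load balancing in the two-norm. arXiv:2511.03345. To appear in {\em SODA}, 2027.
\bibitem{C08} I. Caragiannis. Better bounds for online load balancing on unrelated machines. In {\em SODA}, 2008.
\bibitem{GKP} A. Gupta, R. Krishnaswamy, K. Pruhs. Online primal-dual for non-linear optimization with applications to speed scaling. In {\em WAOA}, 2012.
\bibitem{HPYZ} Z. Huang, K. Patton, P. Yang, J. Zhao. Online correlated exponential clocks. arXiv:2611.11133, 2026.
\bibitem{IKKP} S. Im, N. Kell, J. Kulkarni, D. Panigrahi. Tight bounds for online vector scheduling. In {\em FOCS}, 2015.
\bibitem{KMPS} T. Kesselheim, M. Molinaro, K. Patton, S. Singla. Online algorithms via minimax and posterior matching. arXiv:2608.01616, 2026.
\bibitem{KRR} J. Kulkarni, V. Reis, T. Rothvoss. Optimal online discrepancy minimization. In {\em STOC}, 2024.
\bibitem{LLN} K. Li, Y. Li, V. Nagarajan. Tight analysis for online generalized network design with power functions. arXiv:2611.30912, 2026.
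\bibitem{LX} S. Li, J. Xian. Online unrelated machine load balancing with predictions revisited. In {\em ICML}, 2021.
\bibitem{LSV} L. Lov\'asz, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. {\em European J. Combin.} 7(2), 1986.
\end{thebibliography}

\appendix
\section{Missing Proofs from Section \ref{sec:makespan}}

\subsection{Proof of Lemma \ref{lem:walk}}

Consider one of the steps, say for a piece of job $j$. Let $y_i$ be the load that this piece would add to machine $i$ if it were placed as in $\sigma^*$. That placement is admissible, the current loads are at most $L'$, and the increments of a convex function are non-decreasing. So the increase of $\sum_iF(L_i)$ in this step, plus the toll paid, is at most
\[
\sum_i\big(F(L_i'+y_i)-F(L'_i)\big)+t_{\sigma_j^*j}/n.
\]
We have $y_i\le O_i/n$. If $O_i=0$, the $i$-th term vanishes. Otherwise, convexity gives
\[
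F(L'_i+y_i)-F(L'_i)\le\frac{ny_i}{O_i}\big(F(L'_i+O_i/n)-F(L'_i)\big).
\]
For each $i$, the values $y_i$ of all the steps add up to at most $O_i$. Also, each job has at most $n$ pieces among these steps. Summing over the steps proves the lemma.\qed

\subsection{Proof of Lemma \ref{lem:round}}

We use the following result.

\begin{fact}[{\cite[Theorem 1]{AA}}]\label{fact}
There is a randomized online algorithm that, given any fixed sequence $v_1,\ldots,v_T\in\R^d$ with $\|v_t\|_2\le1$, chooses signs $\xi_t\in\{-1,1\}$ so that each prefix sum $S=\sum_{t\le t'}\xi_tv_t$ is the sum of three, possibly dependent, standard Gaussian vectors.
\end{fact}

By H\"older's inequality, it follows that
\begin{equation}\label{eq:subg}
\E\exp\langle S,\theta\rangle\le\exp\big(9\|\theta\|_2^2/2\big)\qquad\text{for all }\theta\in\R^d.
\end{equation}
The algorithm of \cite{AA} does not use $T$. It initializes its state independently in each coordinate, and a step reads and changes only the coordinates in the support of $v_t$. Coordinates can therefore be created on first use, and $d$ need not be known in advance.

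Our coordinates are pairs $(i,c)\in[m]\times\mathbb Z$. If job $j$ has a piece on machine $i$, let $c:=\lceil\log_2w_{ij}\rceil$, and let $z_{ij}$ be the vector whose only non-zero entry is $w_{ij}/2^c\le1$, in coordinate $(i,c)$. For a fixed input, this involves a fixed finite set of coordinates. For the analysis, let $\theta_i$ have entry $2^c$ in each such coordinate $(i,c)$, and zero in the coordinates of the other machines. Then $\langle z_{ij},\theta_i\rangle=w_{ij}$, and $\langle z_{i'j},\theta_i\rangle=0$ for $i'\ne i$. The non-zero entries of $\theta_i$ are distinct powers of two not exceeding $2s_i$, so
\begin{equation}\label{eq:theta}
\|\theta_i\|_2^2\le\tfrac43(2s_i)^2=\tfrac{16}3s_i^2.
\end{equation}

We run an independent copy of the algorithm of Fact \ref{fact} for each level $l=1,\ldots,\log_2n$. When job $j$ arrives, its $n$ pieces play a knockout tournament. On entering level $l$, each remaining piece represents a fraction $2^{l-1}/n$ of the job. We pair these pieces by a fixed rule. For a pair lying on machines $i$ and $i'$, we give copy $l$ the vector $(z_{ij}-z_{i'j})/\sqrt2$, whose norm is at most $1$. If the sign is $+1$, the first piece survives, and otherwise the second does. The survivor doubles its fraction. The job is assigned to the machine of the last survivor.

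Let $S_l$ be the final signed sum of copy $l$. Over all jobs, level $l$ changes the load of machine $i$ by
\[
Z_{i,l}=\frac{2^{l-1}}n\,\sqrt2\,\langle S_l,\theta_i\rangle,\qquad\text{and}\qquad Y_i-L_i=\sum_lZ_{i,l}.
\]
Condition on all the random choices of copies $1,\ldots,l-1$. This fixes $Z_{i,1},\ldots,Z_{i,l-1}$ and the whole input of copy $l$. By \eqref{eq:subg} and \eqref{eq:theta}, the conditional expectation of $e^{\lambda Z_{i,l}}$ is at most
\[
\exp\Big(\frac92\cdot2\lambda^2\cdot\frac{4^{l-1}}{n^2}\cdot\frac{16}3s_i^2\Big)=\exp\Big(48\lambda^2s_i^2\,\frac{4^{l-1}}{n^2}\Big).
\]
We apply this bound from the last level down to the first. Since $\sum_l4^{l-1}\le n^2/3$, we obtain $\E e^{\lambda(Y_i-L_i)}\le\exp(16\lambda^2s_i^2)$.\qed

\end{document}
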